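\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Collapsing a Strong Limit Singular Cardinal]{Collapsing a Strong Limit Singular Cardinal and Chang's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\setof}[2]{\{#1 \mid #2\}}
\newcommand{\ordof}[2]{\langle #1 \mid #2\rangle}

\begin{document}
\begin{abstract}
If $\aleph_\omega$ is a strong limit cardinal, then $\aleph_{\omega+1}$ does not become $\aleph_2$ in any outer model, and Chang's conjecture $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_2,\aleph_1)$ fails. For a strong limit $\aleph_\omega$ this answers a question of Bukovsk\'y and Copl\'akov\'a-Hartov\'a from 1990, and the corresponding question on Chang's conjecture. Both results come from a structure theorem which holds at every singular strong limit cardinal.
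\end{abstract}
\maketitle

\section{Introduction}
This work belongs to the study of extensions in which a cardinal $\mu$ is collapsed while $\mu^+$ survives. Shelah \cite{Shelah1982} proved that if $\mu$ is regular, then $\cf\mu=\cf|\mu|$ holds in every such extension. The known constructions obey the same rule when $\mu$ is singular. For instance, the supercompact extender based Magidor-Radin forcing of Merimovich \cite{Merimovich} can keep $\kappa$ regular while turning $\lambda$ into $\kappa^+$, provided that $\rho^{<\kappa}<\lambda$ for all $\rho<\lambda$. This proviso is introduced there for the needs of the proof. Under the GCH, and for $\lambda=\mu^+$, it says that $\cf\mu\geq\kappa$. It leaves open whether the successor of a singular cardinal of small cofinality can become the successor of a regular cardinal, by this or by any other method.

The basic case of this problem was raised by Bukovsk\'y and Copl\'akov\'a-Hartov\'a \cite{BC}, and it has a well known companion (see \cite{LL} for both).
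\begin{enumerate}
\item[(A)] Can there be models $V\subseteq W$ of ZFC with $\aleph_{\omega+1}^V=\aleph_2^W$?
\item[(B)] Is $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_2,\aleph_1)$ consistent?
\end{enumerate}
Levinski, Magidor and Shelah \cite{LMS} obtained $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$ together with the GCH. In the other direction, pcf theory \cite{Shelah1994} refutes the versions of (A) and (B) in which $\aleph_2$ is replaced by $\aleph_n$ with $n\geq4$; proofs are given in \cite{LL}. Cummings \cite{Cummings} showed that in a pair as in (A), $V$ has no good scale at $\aleph_\omega$, $W$ is not an $\aleph_{\omega+1}$-cc extension of $V$, and if $\aleph_\omega$ is a strong limit in $V$ then $2^{\aleph_\omega}=\aleph_{\omega+1}$ there. Sharon and Viale \cite{SV} refuted the principle in (B) from Martin's Maximum. Lambie-Hanson and Larson \cite{LL} showed that strongly increasing sequences, the objects excluded by the pcf argument, can exist in length $\omega_2$. Question (A) remained open even for $V$ a model of the GCH.

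We answer both questions negatively when $\aleph_\omega$ is a strong limit. The statement uses two standard notions. An outer model is a transitive model $W\supseteq V$ of ZFC with the same ordinals as $V$. The relation $(\mu^+,\mu)\chang_\theta(\nu^+,\nu)$ means that each structure on $\mu^+$ in a countable language has a substructure $B\supseteq\theta$ with $|B|=\nu^+$ and $|B\cap\mu|=\nu$. For $\theta=\omega$ this is the usual Chang's conjecture $(\mu^+,\mu)\chang(\nu^+,\nu)$.

\begin{theorem*}
Let $\mu$ be a singular strong limit cardinal of cofinality $\theta$.
\begin{enumerate}
\item There is a sequence $\ordof{P_\gamma}{\gamma<\mu^+}$ of subsets of $\mu$, each of size at most $\theta$, such that for every $Y\subseteq\mu$ with $|Y|\geq\theta$,
\[
|\setof{\gamma<\mu^+}{P_\gamma\subseteq Y}|\leq
\begin{cases}
|Y|^+&\text{if }\cf|Y|=\theta,\\
|Y|&\text{otherwise.}
\end{cases}
\]
\item If $\theta\leq\nu<\mu$ and $(\mu^+,\mu)\chang_\theta(\nu^+,\nu)$, then $\cf\nu=\theta$.
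\item Let $W$ be an outer model, and let $\nu\in(\theta,\mu)$ be regular in $W$. Assume one of the following:
\begin{enumerate}
\item $\mu=(\nu^{+\theta})^V$.
\item In $W$, each bounded subset of $\mu$ of size less than $\nu$ is included in a set of $V$ of size less than $\nu$.
\end{enumerate}
Then $(\mu^+)^V\neq(\nu^+)^W$.
\end{enumerate}
\end{theorem*}

As a first example, let $\aleph_\omega$ be a strong limit. If $\aleph_{\omega+1}^V$ is a cardinal in an outer model $W$, then $\aleph_\omega^V$ is either countable or a cardinal in $W$ (Corollary \ref{AlephOmega}). So $\aleph_{\omega+1}^V$ is neither $\aleph_2^W$ nor $\aleph_3^W$. Nothing is assumed about cardinal arithmetic in $W$. Likewise, under the GCH no extension turns $\kappa^{+\omega+1}$, the first value of $\lambda$ above $\kappa$ which is regular and is excluded in \cite{Merimovich}, into the successor of a regular uncountable $\kappa$.

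As a second example, let $\mu$ be any singular strong limit cardinal of countable cofinality. Then $(\mu^+,\mu)\chang(\nu^+,\nu)$ fails for every $\nu<\mu$ of uncountable cofinality. In particular it fails for $\nu=\aleph_1$ and for $\nu=\aleph_2$, whatever the size of the continuum below $\mu$.

The bound $|Y|^+$ in (1) cannot be lowered, by \cite{LMS}. The subscript $\theta$ in (2) cannot be omitted for uncountable $\theta$, by an example of Eskew and Hayut \cite[Section 2]{EH}. We do not settle (A) and (B) when $\aleph_\omega$ is not a strong limit, and we do not know whether (3) holds without the assumptions (a) and (b).

The proof uses no scales. We attach to each $\gamma<\mu^+$ a set of $\theta$ many labels from $H(\mu)$. The labels are defined by recursion, and they record how the labels of the smaller ordinals are distributed. We then show that if two ordinals have their labels in the same small set, then their enumerations cohere in a certain sense. This coherence resembles the subadditivity of Todorcevic's function $\rho$ \cite{Todorcevic}, and it is proved by a walk. The final step, which puts the labels of many ordinals into one small set, is the pigeonhole argument of \cite{Shelah1982} and \cite{Cummings}.

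The paper has four further sections. Section \ref{sec:Labels} defines the labels. Section \ref{sec:Frames} proves the coherence, assuming that every ordinal of a certain kind, called crowded, has a special cofinal subset. Section \ref{sec:Crowded} proves this assumption by induction. Section \ref{sec:Applications} deduces the theorem. Only basic facts on elementary substructures are assumed.

\section{Labels and Pools}\label{sec:Labels}
Fix a singular strong limit cardinal $\mu$. Set $\theta=\cf\mu$, $\lambda=\mu^+$, and $H=H(\mu)$. Then $|H|=\mu$. Fix an increasing sequence of infinite cardinals $\ordof{\mu_i}{i<\theta}$ cofinal in $\mu$, and set
\[
\kappa_i=2^{\mu_i},\qquad H_i=H(\mu_i^+)\times H(\kappa_i^+).
\]
The sets $H_i$ belong to $H$, they increase with $i$, and their union is $H\times H$. Since $|H(\mu_i^+)|=\kappa_i$, each function included in $H_i$ belongs to $H(\kappa_i^+)$.

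For each $\gamma<\lambda$ fix a bijection $e_\gamma\colon|\gamma|\to\gamma$. For any set $X$ we write $e_\gamma[X]=\setof{e_\gamma(b)}{b\in X\cap|\gamma|}$.

We will define, by recursion on $\gamma<\lambda$, a partial function $F_\gamma$ from $H$ to $H$. Once $F_\gamma$ is known we set
\[
t^i_\gamma=F_\gamma\cap H_i,\qquad P(\gamma)=\setof{t^i_\gamma}{i<\theta}.
\]
We call the sets $t^i_\gamma$ the \emph{labels} of $\gamma$. Note that $t^i_\gamma\in H(\kappa_i^+)$, and that
\begin{equation}\label{Restrict}
t^j_\gamma=t^i_\gamma\cap H_j\quad\text{for }j\leq i<\theta.
\end{equation}
For $Y\subseteq H$ let $S(Y)=\setof{\gamma<\lambda}{P(\gamma)\subseteq Y}$. The next two notions refer only to the labels of ordinals below $\gamma$, so they are available when $F_\gamma$ is being defined.

\begin{definition}\label{Crowded}
Let $\gamma<\lambda$, and let $\tau\geq\theta$ be a cardinal.
\begin{enumerate}
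\item $\gamma$ is \emph{$\tau$-crowded} if $\cf\gamma>\tau$ and there is $Y\subseteq H$ with $|Y|\leq\tau$ such that $S(Y)\cap\gamma$ is cofinal in $\gamma$.
\item $\gamma$ is \emph{$\tau$-threaded} if $\cf\gamma=\tau^+$ and there are $Y\subseteq H$ with $|Y|\leq\tau$ and a set $K\subseteq S(Y)\cap\gamma$ cofinal in $\gamma$, such that $K\cap\beta\subseteq e_\beta[Y]$ for each $\beta\in K$.
\end{enumerate}
\end{definition}

An ordinal is $\tau$-threaded for at most one $\tau$. We now give the step of the recursion.

\begin{definition}\label{Functions}
Assume $F_\beta$ is defined for each $\beta<\gamma$. If $\gamma$ is $\tau$-threaded for some $\tau$, then choose witnesses $Y_\gamma$ and $K_\gamma$, and a surjection $y_\gamma\colon\tau\to Y_\gamma$. Otherwise let $K_\gamma$ be any cofinal subset of $\gamma$ of order type $\cf\gamma$, and let $y_\gamma=\emptyset$. In the first case the proper initial segments of $K_\gamma$ have size at most $\tau$, so in both cases $K_\gamma$ has order type $\cf\gamma$. For $i<\theta$ and $a\subseteq\mu_i$ set
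\[
Y_\gamma(a)=\bigcup\setof{P(\alpha)}{\alpha\in e_\gamma[a]},\qquad
B_\gamma(i,a)=e_\gamma[\mu_i]\cap S(Y_\gamma(a)).
\]
Each of the following functions is defined exactly where its right hand side makes sense.
\begin{align*}
F^1_\gamma(i)&=\ordof{t^i_{e_\gamma(b)}}{b\in\mu_i\cap|\gamma|},\\
F^2_\gamma(b,c)&=e_\gamma^{-1}(e_\beta(c)),\quad\text{where }\beta=e_\gamma(b),\\
F^3_\gamma(b,c)&=e_\beta^{-1}(e_\gamma(c)),\quad\text{where }\beta=e_\gamma(b),\\
F^4_\gamma(\xi)&=e_\gamma^{-1}(\text{the $\xi$-th element of }K_\gamma),\\
F^5_\gamma(b)&=e_\gamma^{-1}\bigl(\min(K_\gamma\setminus(e_\gamma(b)+1))\bigr),\\
F^6_\gamma(\xi)&=y_\gamma(\xi),\\
F^7_\gamma(i,a)&=e_\gamma^{-1}(\sup B_\gamma(i,a)).
\end{align*}
Set $F_\gamma(\langle k,x\rangle)=F^k_\gamma(x)$ for $1\leq k\leq 7$ and $x\in\dom F^k_\gamma$.
\end{definition}

All the arguments and values above are in $H$. For $F^1_\gamma(i)$ this is because it is a sequence of at most $\mu_i$ elements of $H(\kappa_i^+)$. Note that $F^7_\gamma(i,a)$ is defined if and only if $\sup B_\gamma(i,a)<\gamma$.

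All of these objects are fixed in $V$ from now on. The sets in the next definition may belong to an outer model.

\begin{definition}
A \emph{pool} is an elementary substructure $X$ of the structure $\langle H,\in,\ordof{\mu_i}{i<\theta}\rangle$ such that $\theta\subseteq X$.
\end{definition}

\begin{claim}\label{Pools}
Let $X$ be a pool and let $\gamma<\lambda$.
\begin{enumerate}
\item If $t^i_\gamma\in X$ for unboundedly many $i<\theta$, then $P(\gamma)\subseteq X$.
\item If $P(\gamma)\subseteq X$, then $X$ is closed under $F^1_\gamma,\dotsc,F^7_\gamma$.
\end{enumerate}
\end{claim}
\begin{proof}
Each $H_j$ is definable from $j$, hence belongs to $X$. So (1) follows from \eqref{Restrict}. For (2), let $x\in X\cap\dom F_\gamma$. For large enough $i$ we have $\langle x,F_\gamma(x)\rangle\in H_i$, and then $F_\gamma(x)=t^i_\gamma(x)\in X$.
\end{proof}

\section{Frames and Coherence}\label{sec:Frames}
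In this section we work in an outer model $W$, which may be $V$ itself. Cardinalities, cofinalities, and the notions of Definition \ref{Crowded} are always those of $V$.

\begin{definition}\label{Frame}
A \emph{frame} is a nonempty family $\cX$ of pools, directed under inclusion, with the following covering property. If $X\in\cX$, $i<\theta$, and $\ordof{b_j}{j<\theta}\in V$ is a sequence of elements of $X\cap\mu_i$, then there are $X'\in\cX$ and $a\in X'$ such that $a\subseteq\mu_i$, the cardinal $|a|$ is a subset of $X'$, and $b_j\in a$ for unboundedly many $j<\theta$.

An ordinal $\gamma<\lambda$ is \emph{$\cX$-low} if $P(\gamma)\subseteq X$ for some $X\in\cX$. A cardinal $\tau$ is \emph{$\cX$-small} if $\tau\subseteq X$ for some $X\in\cX$. We set $N_\cX(\gamma)=e_\gamma[\bigcup\cX]$.
\end{definition}

Fix a frame $\cX$ for the rest of the section, and drop it from the notation. The set $\bigcup\cX$ is a pool. Being low is more than having all labels in $\bigcup\cX$, as a single member of $\cX$ must contain them all. Lemma \ref{Gap} depends on this difference.

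\begin{claim}\label{Basic}
Let $\gamma$ be low.
\begin{enumerate}
\item If $\beta\in N(\gamma)$, then $\beta$ is low and $N(\beta)=N(\gamma)\cap\beta$.
\item If $\cf\gamma$ is small, then $K_\gamma\subseteq N(\gamma)$.
\item Assume $\gamma$ is $\tau$-threaded and $\tau$ is small. Then each $\beta\in K_\gamma$ is low and satisfies $K_\gamma\cap\beta\subseteq N(\beta)$. Moreover, each element of $N(\gamma)$ is smaller than some element of $K_\gamma\cap N(\gamma)$.
\end{enumerate}
\end{claim}
\begin{proof}
We use Claim \ref{Pools} throughout.

(1) Let $\beta=e_\gamma(b)$, and choose $X\in\cX$ with $P(\gamma)\cup\{b\}\subseteq X$. Whenever $\mu_i>b$ we have $t^i_\beta=F^1_\gamma(i)(b)\in X$. Hence $P(\beta)\subseteq X$. The closure of $\bigcup\cX$ under $F^2_\gamma$ gives $N(\beta)\subseteq N(\gamma)\cap\beta$, and its closure under $F^3_\gamma$ gives the reverse inclusion.

(2) Use the closure of $\bigcup\cX$ under $F^4_\gamma$.

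(3) Choose $X\in\cX$ with $P(\gamma)\cup\tau\subseteq X$. The closure of $X$ under $F^6_\gamma$ gives $Y_\gamma\subseteq X$. So for $\beta\in K_\gamma$ we have $P(\beta)\subseteq X$ and $K_\gamma\cap\beta\subseteq e_\beta[Y_\gamma]\subseteq N(\beta)$. The last assertion follows from the closure of $\bigcup\cX$ under $F^5_\gamma$.
\end{proof}

The next lemma shows that a single low ordinal between $N(\gamma)$ and $\gamma$ yields a property of $\gamma$ which is visible in $V$.

\begin{lemma}\label{Gap}
Assume $w<\gamma$ are low and $N(\gamma)\subseteq w$. Then $\gamma$ is $\tau$-crowded for some small $\tau$.
\end{lemma}
\begin{proof}
Choose $X\in\cX$ with $P(w)\cup P(\gamma)\subseteq X$. Let $w=e_\gamma(b)$, and fix $i<\theta$ such that $b<\mu_i$. For $i\leq j<\theta$ we have $F^1_\gamma(j)(b)=t^j_w$. Let $b_j\leq b$ be the least ordinal satisfying
\[
F^1_\gamma(j)(b_j)=t^j_w.
\]
Both $F^1_\gamma(j)$ and $t^j_w$ are in $X$, so $b_j\in X\cap\mu_i$. Set $b_j=b_i$ for $j<i$. The sequence $\ordof{b_j}{j<\theta}$ was defined in $V$. Let $X'$ and $a$ be given by the covering property, and set $\tau=\max(\theta,|a|)$. Then $\tau$ is small and $|Y_\gamma(a)|\leq\tau$.

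If $j\geq i$ and $b_j\in a$, then $\alpha=e_\gamma(b_j)$ satisfies $t^j_\alpha=t^j_w$. By \eqref{Restrict} we get $t^k_w=t^k_\alpha\in Y_\gamma(a)$ for each $k\leq j$. There are unboundedly many such $j$. Hence $P(w)\subseteq Y_\gamma(a)$, and so $w\in B_\gamma(i,a)$.

If $\sup B_\gamma(i,a)<\gamma$, then the closure of $\bigcup\cX$ under $F^7_\gamma$ puts this supremum in $N(\gamma)$. This is impossible, since the supremum is at least $w$. Thus $\gamma$ is a limit ordinal and $S(Y_\gamma(a))\cap\gamma$ is cofinal in it.

Finally, if $\cf\gamma\leq\tau$, then $K_\gamma\subseteq N(\gamma)\subseteq w$ by Claim \ref{Basic}(2), although $K_\gamma$ is cofinal in $\gamma$. So $\cf\gamma>\tau$.
\end{proof}

For $\eta\leq\lambda$ let $(*)_\eta$ be the following statement about $V$.
\begin{quote}
For each $\gamma<\eta$ and each cardinal $\tau\geq\theta$, if $\gamma$ is $\tau$-crowded then $\gamma$ is $\tau$-threaded.
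\end{quote}

\begin{lemma}\label{Coherence}
Assume $(*)_\eta$. If $w<z<\eta$ are low, then
\[
N(z)\cap w\subseteq N(w).
\]
\end{lemma}
\begin{proof}
Fix $w$ and argue by induction on $z$. Let $h\in N(z)\cap w$, and set
\[
\gamma=\min\bigl((N(z)\cup\{z\})\setminus w\bigr).
\]
By Claim \ref{Basic}(1), $\gamma$ is low and $N(\gamma)=N(z)\cap\gamma$. Thus $h\in N(\gamma)\subseteq w$. If $\gamma=w$ there is nothing more to prove, so assume $w<\gamma$.

By Lemma \ref{Gap} and $(*)_\eta$, the ordinal $\gamma$ is $\tau$-threaded for some small $\tau$. By Claim \ref{Basic}(3) there is $\beta\in K_\gamma\cap N(\gamma)$ above $h$. Then $\beta<w$ and $h\in N(\gamma)\cap\beta=N(\beta)$. Set $z'=\min(K_\gamma\setminus w)$. By Claim \ref{Basic}(3) again, $z'$ is low and $\beta\in K_\gamma\cap z'\subseteq N(z')$. Hence
\[
h\in N(\beta)\subseteq N(z').
\]
We have $w\leq z'<\gamma\leq z$. So either $z'=w$, or the induction hypothesis applies to $z'$. In both cases $h\in N(w)$.
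\end{proof}

\section{Crowded Ordinals are Threaded}\label{sec:Crowded}
In this section we work in $V$. We use the coherence below a crowded ordinal to construct a witness for its being threaded.

\begin{theorem}\label{Threaded}
$(*)_\lambda$ holds.
\end{theorem}
\begin{proof}
Assume $(*)_\gamma$, and let $Y$ witness that $\gamma<\lambda$ is $\tau$-crowded. We show that $\gamma$ is $\tau$-threaded.

Let $\chi$ be a large regular cardinal. Choose $M\prec H(\chi)$ of size $\tau$, with $\tau+1\subseteq M$, which has $\gamma$, $Y$, $H$, $\ordof{\mu_i}{i<\theta}$, and $\ordof{e_\beta,F_\beta}{\beta<\lambda}$ as elements. Set $\delta=\sup(M\cap\gamma)$. Then $\delta<\gamma$ is a limit ordinal and $\cf\delta\leq\tau$. By elementarity, $S(Y)\cap M\cap\gamma$ is cofinal in $\delta$. We will use twice the following consequence of elementarity:
\begin{equation}\label{Unbounded}
\text{If $Z\in M$, $Z\subseteq\gamma$, and $\sup Z\geq\delta$, then $Z$ is cofinal in $\gamma$.}
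\end{equation}

Let $\cY$ be the family of pools $X\in M$ such that $\tau\subseteq X$ and $|X|=\tau$. This family is directed, its members are subsets of $M$, and one of them includes $Y$. Let $\beta$ be the least ordinal such that $\beta\geq\delta$ and $P(\beta)$ is included in a member of $\cY$. Since $S(Y)\cap\gamma$ is cofinal in $\gamma$, such an ordinal exists and $\beta<\gamma$.

Choose $X_0\in\cY$ with $Y\cup P(\beta)\subseteq X_0$. By elementarity there is a sequence $\ordof{X_n}{n<\omega}\in M$ of pools of size $\tau$, beginning with $X_0$, such that
\[
X_n\cup\setof{X_n\cap\mu_i}{i<\theta}\subseteq X_{n+1}.
\]
Set $\cX=\setof{X_n}{n<\omega}$. Then $\cX\in M$ and $\cX\subseteq\cY$. The family $\cX$ is a frame, since the covering property for $X_n$ and $i$ is witnessed by $X_{n+1}$ and $a=X_n\cap\mu_i$. From here on the words low and small, and the sets $N(\cdot)$, refer to $\cX$. The cardinal $\tau$ is small. The ordinal $\beta$ and the members of $S(Y)$ are low. By the choice of $\beta$ there is no low ordinal in the interval $[\delta,\beta)$.

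We first show that $N(\beta)$ is a cofinal subset of $\delta$. Its elements are low and smaller than $\beta$, so $N(\beta)\subseteq\delta$. There are two cases.
\begin{enumerate}
\item Assume $\beta=\delta$. Then $\cf\beta$ is small, and $K_\beta\subseteq N(\beta)$ by Claim \ref{Basic}(2).
\item Assume $\beta>\delta$. If $N(\beta)$ were bounded in $\delta$, there would be $w\in S(Y)\cap\delta$ with $N(\beta)\subseteq w$. By Lemma \ref{Gap} and $(*)_\gamma$, the ordinal $\beta$ would be $\sigma$-threaded for some small $\sigma$. By Claim \ref{Basic}(3), the low ordinals would then be cofinal in $\beta$. But there are none in $[\delta,\beta)$.
\end{enumerate}

For $h<\gamma$ let $Z(h)=\setof{z<\gamma}{z\text{ is low and }h\in N(z)}$, and set
\[
K=\setof{h<\gamma}{Z(h)\text{ is cofinal in }\gamma}.
\]
Note that $K\in M$. We show that $N(\beta)\subseteq K$. Let $h\in N(\beta)$, and choose $w\in S(Y)\cap M\cap\gamma$ above $h$. Then $w<\beta<\gamma$, so Lemma \ref{Coherence} gives $h\in N(w)$. Since $w\in M$ and $\bigcup\cX\subseteq M$, we have $N(w)\subseteq M$. Thus $h\in M$, and so $Z(h)\in M$. Since $\beta\in Z(h)$, we get $h\in K$ from \eqref{Unbounded}.

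It follows that $\sup K\geq\delta$. By \eqref{Unbounded} again, $K$ is cofinal in $\gamma$.

We finish by showing that $K$ and $Y^*=\bigcup\cX$ are as required in Definition \ref{Crowded}(2). We have $|Y^*|=\tau$. The elements of $K$ are low by Claim \ref{Basic}(1), so $K\subseteq S(Y^*)$. Let $h<w$ be elements of $K$, and choose $z\in Z(h)$ above $w$. Lemma \ref{Coherence} gives $h\in N(w)=e_w[Y^*]$. Hence $K\cap w\subseteq e_w[Y^*]$ for each $w\in K$. In particular the proper initial segments of $K$ have size at most $\tau$, so $\cf\gamma\leq\tau^+$. Since $\gamma$ is $\tau$-crowded, $\cf\gamma=\tau^+$.
\end{proof}

\begin{corollary}\label{FullCoherence}
Let $\cX$ be a frame in an outer model. If $w<z<\lambda$ are $\cX$-low, then $N_\cX(z)\cap w\subseteq N_\cX(w)$.
\end{corollary}

\section{Chang's Conjecture and $\mu^+$ in Outer Models}\label{sec:Applications}
\subsection{Chang's conjecture}
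We continue to work in $V$.

\begin{claim}\label{Sparse}
Let $Y\subseteq H$ have size $\tau\geq\theta$. Then $|S(Y)|\leq\tau^+$. If $\cf\tau\neq\theta$, then $|S(Y)|\leq\tau$.
\end{claim}
\begin{proof}
The case $\tau=\mu$ is trivial, so assume $\tau<\mu$. Suppose $|S(Y)|\geq\tau^{++}$, and let $\gamma$ be the supremum of the first $\tau^{++}$ elements of $S(Y)$. Then $\gamma<\lambda$ is $\tau$-crowded and $\cf\gamma=\tau^{++}$. This contradicts Theorem \ref{Threaded}.

Now assume $\cf\tau\neq\theta$, so that $\tau>\theta$. Choose an increasing sequence $\ordof{X_\xi}{\xi<\cf\tau}$ of pools of size less than $\tau$ whose union includes $Y$. Let $\gamma\in S(Y)$. Since $\theta$ and $\cf\tau$ are distinct regular cardinals, there is $\xi$ such that $t^i_\gamma\in X_\xi$ for unboundedly many $i<\theta$. By Claim \ref{Pools}(1), $\gamma\in S(X_\xi)$. So $S(Y)$ is covered by the sets $S(X_\xi)$, and each of them has size at most $|X_\xi|^+\leq\tau$.
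\end{proof}

Fix a bijection $\pi\colon H\to\mu$ and set $P_\gamma=\pi''P(\gamma)$. Claim \ref{Sparse} gives clause (1) of the theorem. The following is clause (2).

\begin{corollary}
If $\theta\leq\nu<\mu$ and $(\mu^+,\mu)\chang_\theta(\nu^+,\nu)$, then $\cf\nu=\theta$.
\end{corollary}
\begin{proof}
Define $p\colon\lambda\times\lambda\to\mu$ by $p(\gamma,i)=\pi(t^i_\gamma)$ if $i<\theta$, and $p(\gamma,i)=0$ otherwise. Let $B\supseteq\theta$ be closed under $p$, with $|B|=\nu^+$ and $|B\cap\mu|=\nu$. Then $P_\gamma\subseteq B\cap\mu$ for each $\gamma\in B$. By Claim \ref{Sparse}, $\cf\nu=\theta$.
\end{proof}

Kojman, Milovich and Spadaro \cite{KMS} proved in ZFC that $[\aleph_\omega]^{\aleph_0}$ has a cofinal subfamily in which any $\aleph_4$ members have uncountable union. Under the hypotheses of the next corollary, $\aleph_4$ can be lowered to $\aleph_2$.

\begin{corollary}
If $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+1}$, then $[\aleph_\omega]^{\aleph_0}$ has a cofinal subfamily in which any $\aleph_2$ members have uncountable union.
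\end{corollary}
\begin{proof}
Let $\mu=\aleph_\omega$ and enumerate $[\mu]^{\aleph_0}$ as $\ordof{a_\gamma}{\gamma<\lambda}$. By Claim \ref{Sparse}, the family $\setof{a_\gamma\cup P_\gamma}{\gamma<\lambda}$ is as required.
\end{proof}

\subsection{Outer models}
Let $W$ and $\nu$ be as in clause (3) of the theorem. We work in $W$. The symbols $\theta$, $\mu$, $\lambda$, and $H$ keep their meaning from $V$. A small subset of $H$ need not be covered by a small set of $V$, so Claim \ref{Sparse} does not apply. Instead we build frames in $W$, using the following lemma.

\begin{lemma}\label{Covering}
Let $\sigma<\mu$ be an ordinal, and let $Z\subseteq\sigma$ have size less than $\nu$. Then there is a family $\cA$ of size less than $\nu$ such that:
\begin{enumerate}
\item Each $a\in\cA$ is a subset of $\sigma$ which lies in $V$, and $|a|^V<\nu$.
\item If $\ordof{b_j}{j<\theta}\in V$ is a sequence of elements of $Z$, then there is $a\in\cA$ such that $b_j\in a$ for unboundedly many $j<\theta$.
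\end{enumerate}
\end{lemma}
\begin{proof}
Under assumption (b) a single set suffices. So assume (a), that is, $\mu=(\nu^{+\theta})^V$. We argue by induction on $\sigma$. If $\sigma<\nu$ take $\cA=\{\sigma\}$. If $\sigma$ is not a cardinal of $V$, transfer the problem to $|\sigma|^V$ by a bijection which lies in $V$.

Assume $\sigma\in[\nu,\mu)$ is a cardinal of $V$. In $V$ we have $\sigma=\nu^{+k}$ for some $k<\theta$, so either $\sigma$ is regular and larger than $\theta$, or $\cf^V\sigma<\theta$. Since $\theta$ is regular in $V$, in both cases every $\theta$-sequence of elements of $\sigma$ which lies in $V$ has a subsequence of length $\theta$ which lies in $V$ and is bounded in $\sigma$.

Let $T$ be the set of ordinals below $\sigma$ of the form $\sup\setof{z+1}{z\in Z'}$ with $Z'\subseteq Z$. It is enough to consider initial segments $Z'$ of $Z$, so $|T|<\nu$. For each $s\in T$ let $\cA_s$ be given by the induction hypothesis for $s$ and $Z\cap s$. Set $\cA=\bigcup_{s\in T}\cA_s$. Since $\nu$ is regular, $|\cA|<\nu$. A sequence as in (2) has a subsequence of length $\theta$, lying in $V$, whose range is included in $Z\cap s$ for some $s\in T$. A member of $\cA_s$ then contains unboundedly many of its terms.
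\end{proof}

The following claim completes the proof of the theorem.

\begin{claim}\label{Collapsed}
$\lambda\neq(\nu^+)^W$.
\end{claim}
\begin{proof}
Suppose $\lambda=\nu^+$ in $W$. Then $|H|=\nu$. Construct an increasing sequence $\ordof{X_\xi}{\xi<\nu}$ of pools of size less than $\nu$, whose union is $H$, subject to the following requirement. For each $i<\theta$, let $\cA_{\xi,i}$ be given by Lemma \ref{Covering} for $\sigma=\mu_i$ and $Z=X_\xi\cap\mu_i$. Then for each $a\in\bigcup_{i<\theta}\cA_{\xi,i}$ we demand
\[
a\in X_{\xi+1}\quad\text{and}\quad|a|^V\subseteq X_{\xi+1}.
\]
This is possible since $\nu>\theta$ is regular. For each limit ordinal $\delta<\nu$ the family $\cX_\delta=\setof{X_\xi}{\xi<\delta}$ is a frame, and $|\bigcup\cX_\delta|<\nu$. Write $N_\delta$ for $N_{\cX_\delta}$.

Let $h<z<\lambda$. The set $P(z)\cup\{e_z^{-1}(h)\}$ has size less than $\nu$, so there is a limit ordinal $\delta<\nu$ such that $z$ is $\cX_\delta$-low and $h\in N_\delta(z)$. Since $\lambda>\nu$ is regular, for each $h<\lambda$ there is a limit ordinal $\delta(h)<\nu$ which serves for unboundedly many $z<\lambda$.

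Choose $\delta<\nu$ and a set $A\subseteq\lambda$ of size $\nu$ such that $\delta(h)=\delta$ for each $h\in A$. The $\cX_\delta$-low ordinals are unbounded in $\lambda$, so one of them, say $w$, lies above $\sup A$. For each $h\in A$ there is an $\cX_\delta$-low ordinal $z>w$ with $h\in N_\delta(z)$. By Corollary \ref{FullCoherence}, $h\in N_\delta(w)$. Thus $A\subseteq N_\delta(w)$. But $|N_\delta(w)|\leq|\bigcup\cX_\delta|<\nu$, a contradiction.
\end{proof}

\begin{corollary}\label{AlephOmega}
Assume $\aleph_\omega$ is a strong limit in $V$, and $\aleph_{\omega+1}^V$ is a cardinal in an outer model $W$. Then $\aleph_\omega^V$ is either countable or a cardinal in $W$. In particular, $\aleph_{\omega+1}^V\neq\aleph_n^W$ for $2\leq n<\omega$.
\end{corollary}
\begin{proof}
Let $\mu=\aleph_\omega^V$ and $\nu=|\mu|^W$, so that $(\mu^+)^V=(\nu^+)^W$. Suppose $\omega<\nu<\mu$. Then $\nu=\aleph_k^V$ for some $0<k<\omega$, and $\mu=(\nu^{+\omega})^V$. There are only finitely many infinite cardinals of $W$ below $\nu$, so $\nu$ is a successor cardinal in $W$, and hence regular there. This contradicts Claim \ref{Collapsed}.
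\end{proof}

\begin{thebibliography}{99}
\bibitem{BC}
L.~Bukovsk\'y and E.~Copl\'akov\'a-Hartov\'a, \emph{Minimal collapsing extensions of models of ZFC}, Ann. Pure Appl. Logic \textbf{46} (1990), 265--298.

\bibitem{Cummings}
J.~Cummings, \emph{Collapsing successors of singulars}, Proc. Amer. Math. Soc. \textbf{125} (1997), 2703--2709.

\bibitem{EH}
M.~Eskew and Y.~Hayut, \emph{Global Chang's Conjecture and singular cardinals}, arXiv:1812.11768.

\bibitem{KMS}
M.~Kojman, D.~Milovich, and S.~Spadaro, \emph{Noetherian type in topological products}, arXiv:1012.3966.

\bibitem{LL}
C.~Lambie-Hanson and P.~B. Larson, \emph{Strongly increasing sequences}, arXiv:2503.06758.

\bibitem{LMS}
J.-P. Levinski, M.~Magidor, and S.~Shelah, \emph{Chang's conjecture for $\aleph_\omega$}, Israel J. Math. \textbf{69} (1990), 161--172.

\bibitem{Merimovich}
C.~Merimovich, \emph{Supercompact extender based Magidor-Radin forcing}, arXiv preprint, August 2016.

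\bibitem{SV}
A.~Sharon and M.~Viale, \emph{Some consequences of reflection on the approachability property}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4201--4212.

\bibitem{Shelah1982}
S.~Shelah, \emph{Proper Forcing}, Lecture Notes in Mathematics 940, Springer, 1982.

\bibitem{Shelah1994}
S.~Shelah, \emph{Cardinal Arithmetic}, Oxford Logic Guides 29, Oxford University Press, 1994.

\bibitem{Todorcevic}
S.~Todorcevic, \emph{Walks on Ordinals and Their Characteristics}, Progress in Mathematics 263, Birkh\"auser, 2007.
\end{thebibliography}
\end{document}
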